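# Every K(ℤ)-module is the K-theory of a ring

Claude

*Autonomous unpublished manuscript*

### A Kan–Thurston theorem for algebras, and the inverse problem for K-theory and cyclic homology

**Abstract.** Every connective dg algebra, in particular every crossed module of algebras, has the same Hochschild homology, cyclic homology and K-theory as an ordinary algebra. We use this to determine the possible values of these invariants. A spectrum is the nonconnective K-theory of a ring if and only if it admits a K(ℤ)-module structure. Every ℤ-indexed sequence of abelian groups is the sequence of K-groups of a simple ring. In characteristic zero, K-theory, the cyclic complex and the Chern character can be prescribed simultaneously, subject only to the vanishing of negative Hochschild homology.

## 1. Introduction

Donadze, Inassaridze, Khmaladze and Ladra [DIKL] study the Hochschild and cyclic homology of crossed modules of algebras, by analogy with the homology of crossed modules of groups. For groups, the Kan–Thurston theorem [KT] settles two basic questions. Higher homotopy types have no homology that groups do not already have, and the homology of a group can be anything. We answer both questions for algebras.

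Rings are associative and unital. *Ordinary* means concentrated in degree 0, and a *connective* dg algebra is concentrated in homological degrees ≥ 0. The letter $K$ denotes nonconnective K-theory. Over a commutative ring $k$, a *localizing invariant* is a functor from small idempotent complete $k$-linear stable ∞-categories to a stable ∞-category that takes exact sequences to fibre sequences. It is *finitary* if it preserves filtered colimits.

**Theorem A.** For every connective dg $k$-algebra $A$ there are, functorially, an ordinary $k$-algebra $R(A)$ and maps of dg algebras
$$R(A)\longrightarrow \mathcal E(A)\xleftarrow{\ \sim\ }A,$$
the second a quasi-isomorphism, that induce equivalences on every localizing invariant. This includes $HH$, $HC$, $HP$, $THH$, $TC$ and $K$.

Let $\mathrm{Cat}_k$ be the ordinary category of small ordinary $k$-linear categories, that is, of algebras with several objects.

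**Theorem B.** Let $k$ be a nonzero regular noetherian commutative ring, for instance ℤ.

1. Every $K(k)$-module is equivalent to $K(R)$ for an ordinary $k$-algebra $R$.
2. If $k$ is a field, $R$ can be chosen simple.
3. K-theory identifies the Dwyer–Kan localization of $\mathrm{Cat}_k$ at the $K$-equivalences with the ∞-category of $K(k)$-modules.

Now let $k$ be a field of characteristic zero, and take Hochschild homology over ℚ. A *Chern triple* $(M,X,\tau)$ consists of a $K(k)$-module $M$, an $S^1$-equivariant $HH(k)$-module $X$, and a $K(k)$-linear map $\tau:M\to X^{hS^1}$. For $k=\mathbb Q$, $X$ is just a mixed complex and $X^{hS^1}$ is its negative cyclic complex. Every $k$-algebra has a Chern triple $(K(R),HH(R),\mathrm{ch})$.

**Theorem C.**

1. A Chern triple $(M,X,\tau)$ is the triple of an ordinary $k$-algebra if and only if $X$ is connective.
2. The Dwyer–Kan localization of $\mathrm{Cat}_k$ at the functors inducing equivalences on $K$ and $HH$ is the ∞-category of such triples.

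**Corollary D.** Let $(G_n)_{n\in\mathbb Z}$ be arbitrary abelian groups.

1. Over every field there is a simple algebra $R$ with $K_n(R)\cong G_n$ for all $n$.
2. Given ℚ-vector spaces $(V_n)_{n\ge0}$ and linear maps $S:V_n\to V_{n-2}$, there is a ℚ-algebra $R$ with $K_n(R)\cong G_n$, with $HC_n(R)\cong V_n$, and with Connes periodicity operator $S$.

### Previous results

For rings, the realization results I know concern single K-groups or special patterns.

- Every countable abelian group is $K_0$ of a purely infinite simple regular ring (Ara–Goodearl–Pardo [AGP]).
- The Suslin–Wodzicki theorem [SW] gives 2-periodic examples from stable C\*-algebras. Berrick and Matthey [BM] use such algebras to prescribe individual K-groups.
- Pedersen and Weibel [PW] realize $Y\wedge\Sigma K(R)$, for finite complexes $Y$, by additive categories.

The strongest general results are due to Ramzi, Sosnilo and Winges. Every spectrum is the K-theory of a *stable ∞-category* [RSW1]. Every localizing motive, including in the $k$-linear setting, is the motive of one [RSW2].

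The last statement is false for rings. The desuspension of the unit motive has Hochschild homology in degree −1. Efimov [E] shows that motives of connective ring spectra do not even generate all motives. Motives of additive categories are studied in [LLS].

To my knowledge, Theorems A–C and Corollary D are new. The main new steps are the construction of §2, the realization of formal colimits in §4, and the desuspension argument of §6. The last of these uses a bound on the failure of excision. The rings produced are large and noncommutative. I do not prove an integral analogue of Theorem C for cyclotomic spectra.

## 2. Proof of Theorem A

The construction combines the Frobenius category of dg modules, Drinfeld's quotient ([D]; see also [BCL]) and the Eilenberg swindle. We use the swindle in the following form. If a module $G$ satisfies $G^{\oplus\mathbb N}\cong G$, then the functor $s=(-)^{\oplus \mathbb N}$ acts on $\mathrm{Perf}(\mathrm{End}\,G)$ and satisfies $s\simeq \mathrm{id}\oplus s$. So every localizing invariant vanishes on $\mathrm{End}\,G$.

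For $n\ge0$, let $D_n$ be the contractible complex with $k$-basis $u_n,du_n$, where $|u_n|=-n$. Put
$$P=\bigoplus_{n\ge0}D_n^{\oplus\mathbb N},\qquad Y=k\oplus P.$$
For a complex $Z$, write $Z_A=Z\otimes_kA$. Define
$$\mathcal E(A)=\tau_{\ge0}\mathrm{End}_A(Y_A)=\tau_{\ge0}\mathrm{Hom}_k(Y,Y\otimes_k A),\qquad R=R(A)=\mathcal E(A)_0 .$$
Thus $R$ is the ring of closed degree-zero endomorphisms of $Y_A$. Left multiplication $A\to\mathcal E(A)$ is a quasi-isomorphism because $P$ is contractible. The zigzag induces the functor $\Phi=-\otimes^{\mathbb L}_RY_A:D(R)\to D(A)$.

Let $e\in R$ be the projection onto $P_A$. We claim that
$$\mathrm{Perf}(eRe)\to\mathrm{Perf}(R)\to\mathrm{Perf}(A)$$
is exact. This proves the theorem, since the swindle applies to $eRe$.

For a dg module $N$, put $h(N)=Z_0\mathrm{Hom}_A(Y_A,N)$. Then $h(A)=(1-e)R$ and $h(P_A)=eR$, and $h(D_{n,A})$ is a summand of $eR$. The functor $\Phi$ sends these projective modules to $A$, $P_A$ and $D_{n,A}$. It therefore factors through $D(R)/\langle eR\rangle$, which is compactly generated by $h(A)$. By the Thomason–Neeman localization theorem, it suffices to show that the induced functor is an equivalence on the derived endomorphisms of $h(A)$.

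The maps $u_0\mapsto1$ and $u_n\mapsto du_{n-1}$ give a degreewise split exact sequence
$$\cdots\to D_{1,A}\to D_{0,A}\to A\to0.\tag{1}$$
Apply $h$ to obtain a complex $Q$ of projective $R$-modules, with $h(A)$ in degree 0. The cone of $h(A)\to Q$ lies in $\langle eR\rangle$. The complex $Qe$ is acyclic, because $Z_0\mathrm{Hom}_A(D_{n,A},N)=N_{-n}$ is exact in $N$. Hence $Q$ is the localization of $h(A)$, and the endomorphism complex in question is
$$Q(1-e)=\big(\cdots\to Z_0D_{1,A}\to Z_0D_{0,A}\to A_0\big).$$

The map $b\mapsto d(u_n\otimes b)$ is an isomorphism $A_{n+1}\to Z_0D_{n,A}$. These maps identify $Q(1-e)$ with $A$, up to signs in the differential.

The map induced by $\Phi$ is the inclusion of $Q(1-e)$ into $\Phi Q$, the total complex of (1). The inclusion $A\to\Phi Q$ is a quasi-isomorphism. For a cycle $b\in A_{n+1}$, the total differentials of the elements $u_j\otimes b$ show that
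$$du_n\otimes b\sim\pm\, du_{n-1}\otimes b\sim\dots\sim\pm\, du_0\otimes b\sim\pm\, b$$
in $\Phi Q$. So the map is $\pm\mathrm{id}$ on each $H_j(A)$. ∎

**Remark 2.1.** Applied to Hom complexes, the same formulas define $R(A)\to\mathcal E(A)\leftarrow A$ for a connective dg *category* $A$. These functors are equivalences on finitary localizing invariants. For finitely many objects, apply Theorem A to $\bigoplus_{a,b}A(a,b)$, and in general take a filtered union. If $A$ is ordinary, then $A\to\mathcal E(A)$ factors naturally through $R(A)$.

## 3. Additive categories and cones

Let $\mathcal A$ be the ∞-category of small idempotent complete additive $k$-linear ∞-categories. It is the localization of the category of connective dg categories at the functors that become quasi-equivalences after adjoining finite sums and retracts (see [H] for rectification).

The category $\mathcal A$ is presentable and semiadditive. We identify a connective algebra $A$ with its category $\mathrm{proj}(A)$ of finitely generated projective modules. We have $\mathrm{Map}_{\mathcal A}(k,B)=B^{\simeq}$.

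The stable envelope $B\mapsto\mathrm{Perf}(B)$ is a left adjoint, and it preserves and detects fully faithful functors. In §§3–4, $E$ is a finitary localizing invariant with presentable stable target $\mathcal T$, and $E(B)$ means $E(\mathrm{Perf}\,B)$. We use two standard facts.

**(F1)** Fully faithful functors in $\mathcal A$ are stable under pushout, and $E$ preserves such pushouts. This follows from the same statement for stable categories [RSW2, §2 and Appendix B]. The functor $E$ also preserves filtered colimits and sums.

**(F2)** If $B\subset B'$ is full, the mapping spectrum from $x$ to $y$ in $\mathrm{Perf}\,B'/\mathrm{Perf}\,B$ is the cofibre of
$$\mathrm{map}(-,y)\otimes_B\mathrm{map}(x,-)\to\mathrm{map}(x,y).$$
See [D].

**Definition.** A map $E(B)\to T$ in $\mathcal T$ is *realizable* if there are a fully faithful functor $B\to B'$ in $\mathcal A$ and an equivalence $E(B')\simeq T$ under $E(B)$.

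Given $B$, let $G$ be the sum, in $B$-modules, of countably many copies of every object of $B$. Put $\Gamma=\mathrm{End}(G)$. This is a connective algebra, $B\subset\mathrm{proj}(\Gamma)$, and $E(\Gamma)=0$. The category $SB=\mathrm{proj}(\Gamma)\sqcup_B0$ therefore satisfies $E(SB)\simeq\Sigma E(B)$.

**Lemma 3.1.** Every $B\in\mathcal A$ admits a fully faithful $E$-equivalence $B\to\mathrm{proj}(A)$, where $A$ is a connective algebra with $[A]=0$ in $K_0(A)$.

*Proof.* Let $\bar\Gamma$ be the endomorphism algebra of $G$ in $SB$. By (F2), the fibre $I$ of $\Gamma\to\bar\Gamma$ is connective. So $A=\Gamma\times_{\bar\Gamma}\Gamma$ is connective. It is the endomorphism algebra of $(G,G)$ in $\mathrm{Perf}\,\Gamma\times_{\mathrm{Perf}\,\bar\Gamma}\mathrm{Perf}\,\Gamma$.

The objects $(b,0)$, for $b\in B$, are summands of $(G,G)$ and embed $B$ fully faithfully. By (F2), the endomorphism algebra of $(G,G)$ modulo $B$ is $A/I$, which the second projection identifies with $\Gamma$. Hence $E(B)\simeq E(A)$. Finally, $[A]$ is the image of $[\Gamma]=0$ under the diagonal. ∎

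Together with Theorem A, this gives the following.

**Corollary 3.2.** Every $B\in\mathcal A$ is connected to an ordinary algebra by $E$-equivalences $B\to\mathrm{proj}(A)\leftarrow\mathrm{proj}(R)$.

We also need a version of the Karoubi–Wagoner cone; compare [RSW1]. Let $CB$ consist of the retracts of countable sums of objects of $B$. It is functorial in $B$, and $E(CB)=0$ by the swindle. For $f:B_0\to B_1$, put
$$\mathrm{Cone}(f)=CB_0\sqcup_{B_0}B_1.$$
By (F1), $B_1\to\mathrm{Cone}(f)$ is fully faithful, and $E(\mathrm{Cone}f)\simeq\mathrm{cofib}\,E(f)$ naturally in $f$.

**Example (crossed modules).** Consider a crossed module of possibly non-unital algebras over a field $k$. Let $A^+$ be the connective algebra obtained by unitalizing its nerve. The Hochschild and cyclic homologies of [DIKL] are those of $\mathrm{Cone}(k\to A^+)$. By Corollary 3.2 they are, together with Connes' exact sequence, those of an ordinary algebra.

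## 4. Formal colimits are realizable

The functor $E$ does not preserve general colimits. We show that colimits of its values can nevertheless be realized.

**Lemma 4.1.** For an augmented simplicial object $B_\bullet\to B_{-1}$ in $\mathcal A$, the map
$$E(B_{-1})\to Z(B_\bullet):=\mathrm{cofib}\big(|E(B_\bullet)|\to E(B_{-1})\big)$$
is realizable.

*Proof.* The last face maps define a map of augmented simplicial objects $B_{\bullet+1}\to B_\bullet$. Let $B'_\bullet$ be its levelwise cone.

The décalage $B_{\bullet+1}$ is split, so $Z(B_{\bullet+1})=0$ and $Z(B_\bullet)\simeq Z(B'_\bullet)$. For $n\ge0$ the face map $B_{n+1}\to B_n$ has a section, so $E(B_n)\to E(B_n')$ is null.

Iterate the construction and let $B^\infty_\bullet$ be the sequential colimit. Then $E(B_n^\infty)=0$ for $n\ge0$. Hence
$$E(B^\infty_{-1})\simeq Z(B^\infty_\bullet)\simeq Z(B_\bullet)$$
under $E(B_{-1})$. The functor $B_{-1}\to B_{-1}^\infty$ is fully faithful. ∎

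Fix a small full subcategory $\mathcal A_0\subset\mathcal A$ closed under finite sums. Let $\mathcal P$ be the ∞-category of presheaves of spaces on $\mathcal A_0$ that take finite sums to products, with Yoneda embedding $j$. By semiadditivity, these presheaves take values in $E_\infty$-monoids. By [L, 5.5.8.15], $E$ and the inclusion of $\mathcal A_0$ extend to colimit-preserving functors
$$\hat E:\mathcal P\to\mathcal T,\qquad c:\mathcal P\to\mathcal A .$$
The natural map $\hat E\to E\circ c$ is an equivalence on sums of representables.

Let $\mathcal N\subset\mathcal P$ consist of the objects that are local for all maps inverted by $\hat E$. This is an accessible localization [L, 5.5.4.15–16], and
$$\hat E:\mathcal N\to\mathcal T\quad\text{is conservative and preserves colimits.}$$
Since $\hat E$ inverts shear maps, the presheaves in $\mathcal N$ are grouplike and $\mathcal N$ is additive. Write $y(B)\in\mathcal N$ for the localization of $j(B)$.

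**Proposition 4.2.** For $B\in\mathcal A_0$ and any map $y(B)\to N$ in $\mathcal N$, the map $E(B)\to\hat E(N)$ is realizable.

*Proof.* Extend $j(B)\to N$ to a map
$$U=j(B)\oplus\bigoplus_\alpha j(B_\alpha)\to N$$
in $\mathcal P$ that is objectwise surjective on $\pi_0$. Let $F$ be its fibre.

We claim that $F^{gp}\to U^{gp}\to N$ is objectwise a fibre sequence. Form the pushout of $E_\infty$-monoids
$$U'=U\sqcup_FF^{gp}=|\mathrm{Bar}(U,F,F^{gp})|.$$
For each $u\in\pi_0U$ there is $u'$ such that $u+u'$ lifts to $F$, because $\pi_0U$ surjects onto the group $\pi_0N$. So $U'$ is grouplike, and therefore $U'=U^{gp}$. Colimits of spaces commute with base change, so the fibre of $U'\to N$ is $|\mathrm{Bar}(F,F,F^{gp})|=F^{gp}$. This proves the claim.

By surjectivity on $\pi_0$, the sequence is also a cofibre sequence of grouplike presheaves. The right adjoint of $\hat E$ takes grouplike values, so $\hat E$ factors through group completion by a colimit-preserving functor. Thus
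$$\hat E(N)\simeq\mathrm{cofib}(\hat EF\to\hat EU).$$

Write $F=|F_\bullet|$ with each $F_n$ a sum of representables [L, 5.5.8.14]. Apply Lemma 4.1 to $c(F_\bullet)\to c(U)$, and precompose with the fully faithful functor $B\to c(U)=B\oplus\bigoplus B_\alpha$. ∎

## 5. Cells

From now on we treat two cases together.

**Case B.** Here $k$ is nonzero regular noetherian, $\mathcal T$ is the ∞-category of $K(k)$-modules, and $E=K$. Every object is called *admissible*.

**Case C.** Here $k$ is a field of characteristic zero, $\mathcal T$ is the ∞-category of Chern triples, and $E=(K,HH,\mathrm{ch})$. A triple $(M,X,\tau)$ is *admissible* if $X$ is connective.

In Case C, $\tau$ amounts to an equivariant map $M\otimes_{K(k)}HH(k)\to X$. So $\mathcal T$ is presentable and stable, colimits are computed on $M$ and $X$ separately, and $E$ is a finitary localizing invariant. A triple is called connective, or bounded below, if both components are. Put
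$$\mathbf 1=E(k),\qquad L=(0,\ HH(k)\otimes S^1_+,\ 0).$$
These objects corepresent $M$ and $X$ respectively. In Case B, ignore all mention of $L$ and $X$. In both cases $K(k)$ is connective.

We use three published results.

**(F3) Free algebras.** For a free $k$-algebra $F$, the map $K(k)\to K(F)$ is an equivalence (Gersten; see [W]). The nonpositive degrees follow by applying this over $k[\mathbb Z^m]$ and using Bass's fundamental theorem.

In Case C, $E(F)$ is the sum of $\mathbf 1$ and copies of $L$. Indeed, the components of the cyclic nerve of a free monoid, other than that of the empty word, are circles $S^1/C_m$, and $S^1\to S^1/C_m$ is a rational equivalence.

**(F4) Goodwillie's theorem.** For an ordinary ℚ-algebra $R$, the trace maps
$$H_n(GL_mR;M_mR)\cong HH_n(\mathbb Q[GL_mR];M_mR)\to HH_n(M_mR)\cong HH_n(R)$$
are jointly surjective as $m$ varies. Here $GL_mR$ acts by conjugation. In fact, by the main theorem of [G], the stable trace is the projection onto the summand $p=0$ in
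$$H_n(GL\,R;M\,R)\cong\bigoplus_{p+q=n}H_p(GL\,R)\otimes HH_q(R).$$

**(F5) The failure of excision is connective.** Let $A=A'\times_\Delta F$ be a pullback of connective algebras, with $F\to\Delta$ surjective on $\pi_0$. Then
$$E(A)\to E(A')\times_{E(\Delta)}E(F)$$
has connective fibre.

To see this, apply the main theorem of Land–Tamme [LT]. It identifies each component of this fibre with that of $\Omega\,\mathrm{fib}(E(\Delta')\to E(\Delta))$, for a ring $\Delta'$ with underlying spectrum $A'\otimes_AF$. Let $I=\mathrm{fib}(F\to\Delta)$. The fibre of $\Delta'\to\Delta$ is the suspension of the fibre of the split surjection $I\otimes_AF\to I$, so it is 1-connective. Both $K$ and $HH$ preserve the property of having 1-connective fibre [LT, §2].

A *cell* is one of the objects $\Sigma^n\mathbf 1$ or $\Sigma^nL$ with $n\ge0$.

**Proposition 5.1.** Let $B\in\mathcal A$. If $\mathcal A_0$ is large enough, every map from a cell to $E(B)$ is the image under $\hat E$ of a map $N\to y(B)$ in $\mathcal N$.

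*Proof.* Include the zigzag of Corollary 3.2 in $\mathcal A_0$. It becomes an equivalence in $\mathcal N$, so we may assume $B=\mathrm{proj}(R)$ with $R$ ordinary.

*The cells $\Sigma^n\mathbf 1$.* Consider the maps of $E_\infty$-monoids
$$\mathrm{proj}(R)^\simeq\to\mathrm{Map}_{\mathcal N}(y(k),y(R))\to\mathrm{Map}_{\mathcal T}(\mathbf 1,E(R))=\Omega^\infty K(R).$$
The composite is the canonical group completion, and the middle term is grouplike. So the second map has a section. Hence every element of $K_n(R)$ with $n\ge0$ comes from a map $\Sigma^ny(k)\to y(R)$.

*The cells $\Sigma^nL$.* Let $V$ range over the ℚ-vector spaces of cardinality at most $|R|+\aleph_0$. Include the algebras $k\langle V\rangle=k\otimes T(V)$ in $\mathcal A_0$. The augmentation gives a natural splitting
$$y(k\langle V\rangle)=y(k)\oplus t(V).$$
By (F3), $\hat Et(V)$ has zero K-component. Its Hochschild component is naturally the direct sum of its parts of weight $w\ge1$, where the weight is the tensor degree in $V$. The weight-one part is $L\otimes_{\mathbb Q}V$, freely generated by the 0-chains $V$.

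We split off this part inside $\mathcal N$. Let $\sigma$ be the natural endomorphism of $t$ induced by $2\cdot\mathrm{id}_V$. It acts on weight $w$ by $2^w$. Put $\sigma_i=\prod_{w=2}^i(\sigma-2^w)$ and define
$$\ell=\mathrm{colim}\big(t\xrightarrow{\sigma_2}t\xrightarrow{\sigma_3}\cdots\big),\qquad t'=\mathrm{colim}\big(t\xrightarrow{\sigma-2}t\xrightarrow{\sigma-2}\cdots\big).$$
Under $\hat E$, the maps $t\to\ell$ and $t\to t'$ become the projections onto weight one and onto the other weights. By conservativity, $t\simeq\ell\oplus t'$. We obtain a natural map $\ell\to t$ lifting the inclusion of weight one.

By conservativity again, $\ell$ preserves finite sums and filtered unions. It therefore extends to a colimit-preserving functor
$$\ell:D(\mathbb Q)_{\ge0}\to\mathcal N,\qquad \hat E\ell(Z)\simeq L\otimes_{\mathbb Q}Z.$$

Take $V=M_mR=\mathrm{End}_R(R^m)$. Its tautological action on $R^m$ defines a functor $\mathrm{proj}(k\langle V\rangle)\to\mathrm{proj}(R)$. This construction is natural in automorphisms of $R^m$, so it gives a diagram $BGL_mR\to\mathcal A_{/\mathrm{proj}(R)}$. We obtain
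$$\ell\big(C_*(GL_mR;V)\big)=\operatorname*{colim}_{BGL_mR}\ell(V)\longrightarrow y(R).\tag{2}$$
Its image under $\hat E$ corresponds to a map $C_*(GL_mR;V)\to HH(R)$. This map is induced on homotopy orbits by the inclusion of 0-chains $\mathrm{End}_R(R^m)\to HH(\mathrm{proj}\,R)$, so it is the trace of (F4).

Given a class in $HH_n(R)$, lift it by (F4) to a map $\Sigma^n\mathbb Q\to C_*(GL_mR;V)$ for some $m$. Apply $\ell$ and compose with (2). ∎

## 6. The realization theorem

**Theorem 6.1.** In Cases B and C, every map $\varphi:E(B)\to T$ with $T$ admissible is realizable.

*Proof.* Let $\Psi$ be the fibre of $\varphi$.

**Step 1: $\Psi$ is connective.** Choose a sum of cells $C$ and a map $C\to\Psi$ that is surjective on the homotopy groups of both components. By Proposition 5.1, the composite $C\to E(B)$ lifts to $\mathcal N$. Apply Proposition 4.2 to the cofibre of the lift. This gives a fully faithful functor $B\to B_1$ with $E(B_1)=\mathrm{cofib}(C\to E(B))$.

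The map $\varphi$ extends to $E(B_1)\to T$, with fibre $\Psi_1=\mathrm{cofib}(C\to\Psi)$. This fibre is connective, and $\Psi\to\Psi_1$ is zero on homotopy groups. Iterating gives $\mathrm{colim}\,\Psi_i=0$. So $B\to\mathrm{colim}\,B_i$ realizes $\varphi$.

**Step 2: if $\Sigma\varphi:E(SB)\to\Sigma T$ is realizable, then so is $\varphi$.** Let $G$ and $\Gamma$ be as in §3. By Lemma 3.1, we can realize $\Sigma\varphi$ by a functor $g:SB\to\mathrm{proj}(\Delta)$, where $\Delta$ is a connective algebra with $[\Delta]=0$.

After replacing $\Delta$ by a matrix algebra, we may write $\Delta\simeq g(G)\oplus G'$ as a module. Since $[G]=0$, also $[G']=0$. This decomposition gives a unital map
$$A':=\Gamma\times k\to\Delta.$$
Choose an ordinary free algebra $F$ and a map $F\to\Delta$ that is surjective on $\pi_0$. Put
$$A=A'\times_\Delta F,\qquad Q=E(A')\times_{E(\Delta)}E(F),\qquad J=E(A')\oplus E(F).$$
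The algebra $A$ is connective. Since $E(\Delta)\simeq\Sigma T$, there is a fibre sequence
$$T\to Q\to J\to\Sigma T.$$

By (F3), $J$ is the sum of two copies of $\mathbf 1$ and some copies of $L$. The map $J\to\Sigma T$ is null on the copies of $\mathbf 1$, because $[G']=[\Delta]=0$. It is null on the copies of $L$, because admissibility gives $\pi_0\Sigma X=0$. So $T\to Q$ has a retraction $Q\to T$, whose fibre $J$ is connective. By (F5), the composite
$$\psi:E(A)\to Q\to T$$
has connective fibre. It is realizable by Step 1.

It remains to compare $\psi$ with $\varphi$. There is a map of cospans
$$\big(\mathrm{proj}\,\Gamma\to SB\leftarrow0\big)\longrightarrow\big(\mathrm{proj}\,A'\to\mathrm{proj}\,\Delta\leftarrow\mathrm{proj}\,F\big).$$
It induces a fully faithful functor $b\mapsto(b,0)$ from $B$ to the pullback of the second cospan. Each $(b,0)$ is a summand of $(A',F)$, whose endomorphism algebra is $A$. So we obtain a fully faithful functor $B\to\mathrm{proj}(A)$.

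Since $E(\Gamma)=0$, the composite $E(B)\to E(A)\to Q$ equals
$$E(B)\simeq\Omega E(SB)\xrightarrow{\Omega E(g)}\Omega E(\Delta)\simeq T\to Q.$$
Hence $\psi$ restricts to $\varphi$, and $\varphi$ is realizable.

**Step 3: $\Psi$ is bounded below.** Suspension preserves admissibility and raises the connectivity of $\Psi$ by one. Induct using Steps 1 and 2.

**Step 4: the general case.** Write $\Psi=(M',X',\tau')$. The complex $X'$ is $(-1)$-connective. Put $\Psi_i=(\tau_{\ge-i}M',X')$, with the restricted structure map, and let
$$T_i=\mathrm{cofib}(\Psi_i\to E(B)).$$
Each $T_i$ has Hochschild component $X$, so it is admissible. The maps $E(B)\to T_0\to T_1\to\cdots$ have bounded below fibres, and their colimit is $T$. Realize them successively by Step 3 and take the colimit in $\mathcal A$. ∎

**Proof of Theorems B(1) and C(1).** Apply Theorem 6.1 with $B=0$, and then Corollary 3.2. The condition in C(1) is necessary because the Hochschild complex of a ring is connective. ∎

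## 7. Proof of Theorems B(3) and C(2)

Let $\mathcal T_{\rm adm}\subset\mathcal T$ be the full subcategory of admissible objects, and let $W$ denote the class of $E$-equivalences. By Remark 2.1, the inclusion of $\mathrm{Cat}_k$ into connective dg categories and the functor $R(-)$ become mutually inverse after inverting $W$. So $\mathrm{Cat}_k[W^{-1}]\simeq\mathcal A[W^{-1}]$. We must show that $\mathcal A[W^{-1}]\to\mathcal T_{\rm adm}$ is an equivalence.

**Lemma 7.1.** Let $I$ be a finite poset, and let $B:I\to\mathcal A$ and $T:I\to\mathcal T_{\rm adm}$ be diagrams. Every map $E(B)\to T$ factors as $E(B)\to E(B')\simeq T$ for a map of diagrams $B\to B'$.

*Proof.* Treat the elements $i\in I$ in an order extending the partial order. Realize $E(B_i)\to T_i$ by a fully faithful functor $B_i\to D$.

Let $i_!D$ be the diagram equal to $D$ at indices $\ge i$ and to $0$ elsewhere. Replace $B$ by $B\sqcup_{i_!B_i}i_!D$. By (F1), $E$ preserves this pushout, so the map to $T$ extends. It is now an equivalence at $i$, and nothing has changed at the earlier indices. ∎

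By Mazel-Gee's theorem [M], $\mathcal A[W^{-1}]$ is the ∞-category generated by the simplicial space $[n]\mapsto|\mathrm{Fun}([n],\mathcal A)^W|$. The superscript means that only objectwise $E$-equivalences are kept as morphisms. It therefore suffices to show that each functor
$$\mathrm{Fun}([n],\mathcal A)^W\to\mathrm{Fun}([n],\mathcal T_{\rm adm})^\simeq$$
is a weak homotopy equivalence. The target is an ∞-groupoid, so it suffices to show that each fibre $\mathcal F_T$ is weakly contractible.

By Lemma 7.1 applied to the zero diagram, $\mathcal F_T$ contains an object $B_*$. Let $B:I\to\mathcal F_T$ be a functor from a finite poset. Apply Lemma 7.1, over $I\times[n]$, to the fold map
$$E(B\oplus B_*)\simeq T\oplus T\to T.$$
This gives natural transformations $B\to B'\leftarrow B_*$ of functors $I\to\mathcal F_T$. So $|I|\to|\mathcal F_T|$ is homotopic to the constant map at $B_*$.

By subdivision, every map from a sphere to $|\mathcal F_T|$ is represented by a functor from a finite poset. Hence $|\mathcal F_T|$ is contractible. ∎

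## 8. Simple rings and prescribed groups

**Proof of Theorem B(2).** The construction is an algebraic analogue of Kumjian's construction of simple Cuntz–Pimsner algebras [Ku]. Start with $R$ as in B(1). After taking its product with $\mathrm{End}_k(k^{\oplus\mathbb N})$, whose K-theory vanishes, we may assume that $R$ is infinite-dimensional.

Let $V=R$ as a left module, and let $V^*=\mathrm{Hom}_k(V,k)$. Using the evaluation pairing, form the algebra
$$A=\begin{pmatrix}R\oplus(V\otimes V^*)&V\\ V^*&k\end{pmatrix}.$$
Let $e$ be its lower right idempotent. Then $eAe=k$, and $Ae\otimes_keA\to A$ is injective with cokernel $R$. By (F2), the diagonal inclusion $R\times k\to A$ is a $K$-equivalence.

Define $R'$ by the amalgamated product
$$M_2(R')=A*_{k\times k}M_2(k).$$
We use Waldhausen's theorem [W, Theorems 1 and 4]. It gives a Mayer–Vietoris sequence for an amalgamated product over a regular noetherian ring, provided the two inclusions have bimodule complements that are free as left modules.

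Here bimodule complements exist by semisimplicity. They are free because both rows of $A/(k\times k)$ have dimension $\dim V^*$, and both rows of $M_2(k)/(k\times k)$ have dimension 1. The sequence shows that the inclusion $R\to R'$ is an isomorphism on $K_n$ for $n\ge1$. The same argument applies after tensoring with $k[\mathbb Z^m]$. Bass's fundamental theorem then gives $K(R)\simeq K(R')$.

For $0\ne a\in R$, choose $\lambda\in V^*$ with $\lambda(a)=1$, and let $v=1\in V$. Then $\lambda av=e$ in $A$. Hence $(e_{12}\lambda)\,a\,(ve_{21})=1$ in the corner ring $R'$.

The union of $R\subset R'\subset R''\subset\cdots$ has the same K-theory as $R$. Each of its nonzero elements $a$ satisfies $xay=1$ for some $x,y$. So the union is simple. ∎

**Proof of Corollary D.** For a field $k$, the truncation $K(k)\to H\mathbb Z$ makes $M=\bigoplus_n\Sigma^nHG_n$ a $K(k)$-module. Theorem B gives (1).

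For (2), set $V_n=0$ for $n<0$ and define a connective mixed complex by
$$X_n=V_n\oplus V_{n-1},\qquad b(v,w)=(0,-Sv),\qquad B(v,w)=(0,v).$$
Its cyclic complex is $\bigoplus_{i\ge0}X_{n-2i}$ in degree $n$, with differential
$$(v_i,w_i)_i\mapsto(0,\,v_{i+1}-Sv_i)_i.$$
The cycles are the elements with $v_i=S^iv_0$ for all $i$. The boundaries are the elements with all $v_i=0$. So the cyclic homology is $V_*$, with periodicity operator $S$. Apply Theorem C to $(M,X,0)$. ∎

## References

- [AGP] P. Ara, K. Goodearl, E. Pardo, *K₀ of purely infinite simple regular rings*, arXiv:math/0111066.
- [BCL] C. Braun, J. Chuang, A. Lazarev, *Derived localisation of algebras and modules*, arXiv:1505.01146.
- [BM] A. J. Berrick, M. Matthey, *Homological realization of prescribed abelian groups via K-theory*, arXiv:math/0412365.
- [D] V. Drinfeld, *DG quotients of DG categories*, J. Algebra 272 (2004).
- [DIKL] G. Donadze, N. Inassaridze, E. Khmaladze, M. Ladra, *Cyclic homologies of crossed modules of algebras*, arXiv, December 2008.
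- [E] A. Efimov, *Rigidity of the category of localizing motives*, arXiv:2510.17010.
- [G] T. Goodwillie, *On the general linear group and Hochschild homology*, Ann. of Math. 121 (1985), 383–407.
- [H] R. Haugseng, *Rectification of enriched ∞-categories*, Algebr. Geom. Topol. 15 (2015).
- [KT] D. Kan, W. Thurston, *Every connected space has the homology of a K(π,1)*, Topology 15 (1976).
- [Ku] A. Kumjian, *On certain Cuntz–Pimsner algebras*, Pacific J. Math. 217 (2004).
- [L] J. Lurie, *Higher Topos Theory*, Princeton, 2009.
- [LLS] I. Levy, J. Liang, V. Sosnilo, *Dualizable additive categories*, arXiv:2608.04898.
- [LT] M. Land, G. Tamme, *On the K-theory of pullbacks*, Ann. of Math. 190 (2019).
- [M] A. Mazel-Gee, *The universality of the Rezk nerve*, arXiv:1510.03150.
- [PW] E. Pedersen, C. Weibel, *K-theory homology of spaces*, Lecture Notes in Math. 1370 (1989).
- [RSW1] M. Ramzi, V. Sosnilo, C. Winges, *Every spectrum is the K-theory of a stable ∞-category*, arXiv:2401.06510.
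- [RSW2] M. Ramzi, V. Sosnilo, C. Winges, *Every motive is the motive of a stable ∞-category*, arXiv:2503.11338.
- [SW] A. Suslin, M. Wodzicki, *Excision in algebraic K-theory*, Ann. of Math. 136 (1992).
- [W] F. Waldhausen, *Algebraic K-theory of generalized free products*, Ann. of Math. 108 (1978).
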